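\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Remark}{\medskip\noindent\textbf{Remark.} }
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\DD}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\off}{\mathrm{off}}

\title[Quantum limits for complex and quaternionic groups]%
{Quantum limits on quotients of $\SL_n(\mathbb C)$ and $\SL_n(\mathbb H)$\\
and an uncertainty principle near real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

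\begin{document}

\begin{abstract}
We show that every nondegenerate quantum limit on a compact quotient of
$\SL_n(\mathbb C)$ or $\SL_n(\mathbb H)$, $n\geq 3$, dominates a positive
multiple of Haar measure, with a constant depending only on $n$.
No Hecke operators are used. The main obstacle is concentration on closed
orbits of $\SL_n(\mathbb R)$, respectively $\SL_n(\mathbb C)$. These carry
exactly half of the maximal entropy, so even the conjectured entropy bound
does not exclude them. We prove that an eigenfunction near such an orbit is
more localized than its limit measure shows, and that this extra localization
violates an uncertainty principle at the Ehrenfest time.
\end{abstract}

\maketitle

\addtocounter{section}{1}
\addcontentsline{toc}{section}{1. Introduction}

Joint eigenfunctions on a compact locally symmetric space of higher rank are
expected to equidistribute as the spectral parameter grows; see~\cite{SV07}.
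Without Hecke operators this is far out of reach. A weaker question, first
studied by Anantharaman--Silberman~\cite{AS13}, is whether every quantum limit
has a Haar component. We answer it for the complex and quaternionic special
linear groups and all of their cocompact lattices.
Earlier work is reviewed in~\S\ref{s:history}.

Let $\DD$ be $\mathbb C$ or the quaternions $\mathbb H$, let
$d=\dim_{\mathbb R}\DD$, and put
$$
G=\SL_n(\DD),\quad n\geq 3,\qquad X=\Gamma\backslash G,\qquad Y=X/K.
$$
Here $\Gamma$ is any cocompact lattice and $K$ is the group of unitary matrices
in $G$. We write $\vol$ for the Haar probability measure on $X$ and for its
projection to $Y$. Let $\fa$ be the space of real diagonal matrices of trace
zero and let $A=\exp\fa$. An element of $\fa$ is \emph{regular} if its entries
are distinct.

Consider $L^2$ normalized joint eigenfunctions $u_j$ of the invariant
differential operators on $Y$. We parametrize their eigenvalues by
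$\nu_j\in\fa\otimes\mathbb C$, with the tempered parameters being the real ones.
The sequence is \emph{nondegenerate} if
\begin{equation}
  \label{e:nondeg}
|\nu_j|\to\infty,\qquad \nu_j/|\nu_j|\to\tau_\infty\in\fa,\qquad
\tau_\infty\text{ regular}.
\end{equation}
Along a subsequence, the measures $|u_j|^2\vol$ converge to the projection of an
$A$-invariant probability measure $\mu$ on $X$, the microlocal lift of
Silberman--Venkatesh~\cite{SV07}. We call $\mu$ a
\emph{nondegenerate quantum limit}. Its definition is recalled in~\S\ref{s:lift}.

\subsection{Haar component}

Our main result is the following.
\begin{theo}[Haar component]
  \label{t:main}
There is an absolute constant $c>0$ such that every nondegenerate quantum limit
$\mu$ on $X$ satisfies
\begin{equation}
  \label{e:main}
\mu\ \geq\ c_n\vol,\qquad c_n:=c\,n^{-4}2^{-n}.
\end{equation}
\end{theo}
In particular $\mu$ has full support. Applying Theorem~\ref{t:main} to a
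hypothetical sequence of counterexamples, we obtain a lower bound on the mass of
individual eigenfunctions which is linear in the volume.
\begin{theo}[Mass on open sets]
  \label{t:mass}
Fix a nonempty open set $\Omega\subset Y$ and a compact set of regular unit
vectors in $\fa$. Let $u$ be a normalized joint eigenfunction with parameter
$\nu$. If $\nu/|\nu|$ lies in that compact set and $|\nu|$ is large enough, then
$$
\int_\Omega|u|^2\,d\vol\ \geq\ {c_n\over 2}\vol(\Omega).
$$
\end{theo}
We do not prove that $\mu=\vol$, and we do not expect $c_n$ to be optimal.
The proof needs $n\geq 3$, compactness of $X$, and~\eqref{e:nondeg}.
It does not cover groups such as $\mathrm{SO}(p,q)$, where a closed orbit can
occupy more than half of a root space.

\subsection{The uncertainty principle and real forms}

We use the strategy which Dyatlov--Jin~\cite{DJ17} applied to open baker's maps.
There, propagation in the two time directions confines an eigenfunction to
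sparse sets in position and in frequency, and an uncertainty principle gives a
contradiction. Their submultiplicative inequality shows that it is enough to
look at a bounded number of scales.

In our setting position and frequency are the coordinates along two opposite
root groups, and sparse sets come from the leafwise measures of $\mu$.
A bounded number of scales is again enough, and on those scales the uncertainty
principle reduces to a commutator estimate. Roughly,
Proposition~\ref{l:orthogonality} says that a direction in which the
eigenfunction is confined at one time must be orthogonal to every direction in
which it is confined at time $\log|\nu|$ later.

Together with measure rigidity, this reduces Theorem~\ref{t:main} to one case.
It is the case of Haar measures on closed orbits of conjugates of
$\SL_n(\mathbb R)$ when $\DD=\mathbb C$, or of $\SL_n(\mathbb C)$ when
$\DD=\mathbb H$, possibly extended by a circle. We call these subgroups
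\emph{real forms} in both cases. Such orbits do occur. For example, take $n$ odd
and extend scalars in a rational division algebra of degree $n$ to an imaginary
quadratic field.

A real form occupies exactly half of each root space. So the uncertainty
principle alone allows an eigenfunction to stay near real forms, provided their
tangent directions turn by a right angle in time $\log|\nu|$. Such turning can
happen during excursions too rare to be recorded by $\mu$.

To exclude it we use test functions depending on $\nu$. The displacement of a
point from a closed orbit is described by the small off-diagonal entries of a
matrix. The ratio of two entries in one row is an exact linear coordinate along
a root group. By invariance under $A$, this ratio or its inverse is almost
always small. Hence the eigenfunction is confined in \emph{all} directions of
some root space, including those along which $\mu$ is Lebesgue. This works as
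long as the displacement exceeds a small negative power of $|\nu|$
(Proposition~\ref{l:gap}). If it does not, the point stays near one real form for
a fixed fraction of $\log|\nu|$, and there is no turning.

\subsection{Related results}
  \label{s:history}

Entropy bounds for quantum limits in negative curvature are due to
Anantharaman~\cite{An08} and Anantharaman--Nonnenmacher~\cite{AN07}, who
conjectured that the entropy is at least half of that of Liouville measure.

The work closest to ours is~\cite{AS13}. It proves entropy bounds on all compact
locally symmetric spaces and combines them with measure rigidity. This gives a
Haar component for all cocompact lattices in $\SL_3(\mathbb R)$, and for lattices
in $\SL_n(\mathbb R)$ coming from division algebras over $\mathbb Q$.
The use of rigidity to turn lower bounds on leafwise measures into a Haar
component is taken from that paper. For the groups considered here, Haar measure
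on a closed orbit of a real form has exactly half of the maximal entropy for
every element of $A$. Thus Theorem~\ref{t:main} would not follow from the
conjectured entropy bound.

For Hecke eigenfunctions more is known; see Lindenstrauss~\cite{Li06} and
Silberman--Venkatesh~\cite{SV19}. Closed orbits of large subgroups are an
obstacle there too; see Shem-Tov--Silberman~\cite{SS24}.

The fractal uncertainty principle was introduced by Dyatlov--Zahl~\cite{DZ16}
and proved for general regular sets by Bourgain--Dyatlov~\cite{BD18}.
Dyatlov--Jin~\cite{DJ18} used it to prove full support of quantum limits on
hyperbolic surfaces. In higher dimensions, Athreya--Dyatlov--Miller~\cite{ADM}
and Kim--Miller~\cite{KM}, the latter using Cohen's theorem~\cite{Co25}, showed
that the support contains the cosphere bundle of a totally geodesic submanifold.
They do not exclude concentration on such submanifolds, which is the rank one
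counterpart of our problem with real forms. For quantum cat maps,
Dyatlov--J\'ez\'equel~\cite{DJe} give a quantum limit carried by two transversal
invariant subtori. So the turning described above is a real phenomenon in other
systems.

We borrow three more ideas. Wave packets inside an automorphic representation
are the localized vectors of Nelson--Venkatesh~\cite{NV21}. The corrector
in~\eqref{e:egorov-2} reflects the splitting of prequantum dynamics studied by
Faure--Tsujii~\cite{FT15}. Describing the neighborhood of a closed orbit by a
discrete set of vectors is the linearization method of
Dani--Margulis~\cite{DM93}.

\section{Wave packets and propagation}
  \label{s:propagation}

This section constructs wave packets on $X$ and describes their evolution up to
the Ehrenfest time. The main result is Proposition~\ref{l:egorov}.

\subsection{Notation and the microlocal lift}
  \label{s:lift}

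We identify $\fg=\operatorname{Lie}G$ with its dual by
$\langle Z,Z'\rangle=\Re\tr(ZZ')$. Let $M$ be the group of diagonal matrices in
$K$. A root $\alpha=(a,b)$, $a\neq b$, is the form $\alpha(t)=t_a-t_b$ on $\fa$.
Its root space $\fg_\alpha\simeq\DD$ consists of the matrices supported in the
entry $(a,b)$. Let $e_a\in\fa$ be the projection of the $a$-th diagonal unit
matrix, and put
$$
\|t\|=\max_\alpha\alpha(t),\qquad
e_I=\sum_{a\in I}e_a,\qquad
v_\alpha={e_a-e_b\over 2}.
$$
Then $\alpha(v_\alpha)=1$ and $\beta(v_\alpha)\leq 1/2$ for all roots
$\beta\neq\alpha$.

Given $\alpha$, we fix an orthonormal basis $E_1,\dots,E_d$ of $\fg_\alpha$ and
use the adjoint matrices $E_k^*$ as the basis of $\fg_{-\alpha}$. We have
\begin{equation}
  \label{e:pairing}
\langle E_k,E_{k'}^*\rangle=\one_{k=k'},\qquad
\langle t,[E_k,E_{k'}^*]\rangle=\alpha(t)\one_{k=k'}\quad\text{for }t\in\fa.
\end{equation}
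Elements of $\fg$ act on functions by $Z\varphi(x)=\partial_s\varphi(xe^{sZ})|_{s=0}$.
For $t\in\fa$ we put $\varphi_t(x)=\varphi(xe^{-t})$, so that
\begin{equation}
  \label{e:expansion}
E\varphi_t=e^{\alpha(t)}(E\varphi)_t\quad\text{for }E\in\fg_\alpha.
\end{equation}

By~\eqref{e:nondeg}, for large $j$ the parameter $\nu_j$ is real and $u_j$
generates a copy of the unitary spherical principal series $\pi_j$;
see~\cite{SV07} and~\cite[\S1.3]{AS13}. We usually drop the index $j$ and write
$$
h=|\nu_j|^{-1},\qquad \tau=h\nu_j,\qquad T=\log(1/h).
$$
The numbers $\alpha(\tau)$ are bounded away from zero. Unless said otherwise,
constants may depend on $n,\Gamma,\tau_\infty$, but never on $j$.

Realize $\pi_j$ on $L^2(K/M)$, and let $\iota:L^2(K/M)\to L^2(X)$ be the
isometric intertwining operator with $\iota 1=u_j$. In this model
\begin{equation}
  \label{e:model}
d\pi_j(Z)=V_Z+{i\over h}\sigma_Z,\qquad
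\sigma_Z(\theta M)=\langle\theta\tau\theta^{-1},Z\rangle,\quad\theta\in K.
\end{equation}
Here $V_Z$ is a first order differential operator independent of $j$.
If $Z$ is strictly upper triangular, the vector field part of $V_Z$ vanishes at
the base point $eM$. If $Z\in\operatorname{Lie}K$, then $\sigma_Z=0$ and $V_Z$
generates left translation.

For $\varphi\in C^\infty(X)$, the operator $\mathcal T_\varphi=\iota^*\varphi\iota$
has norm at most $\sup|\varphi|$ and satisfies
\begin{equation}
  \label{e:toeplitz}
[d\pi_j(Z),\mathcal T_\varphi]=\mathcal T_{Z\varphi}.
\end{equation}
Pass to a subsequence along which every $\mathcal T_\varphi$ converges weakly.
By~\eqref{e:model} and~\eqref{e:toeplitz}, the limit commutes with the limits of
the functions $\sigma_Z$. These separate the points of $K/M$ because
$\tau_\infty$ is regular. So the limit is multiplication by a function
$b_\varphi$, which is continuous by $K$-equivariance.
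The \emph{quantum limit} is the probability measure defined by
$$
\int_X\varphi\,d\mu=b_\varphi(eM).
$$
This is the lift of~\cite{SV07}. If $\varphi$ is $K$-invariant, then $b_\varphi$
is the constant $\lim\int\varphi|u_j|^2\,d\vol$, so $\mu$ has the stated
projection to $Y$.

Define the symmetric operators
$$
D_Z=h^{-1/2}\Big({h\over i}Z-\langle\tau,Z\rangle\Big),\quad Z\in\fg.
$$
\begin{lemm}
  \label{l:packets}
There are smooth unit vectors $F=F_j$ in the range of $\iota$ such that
$\mu_j:=|F_j|^2\vol$ converges weakly to $\mu$, and for all $Z_1,\dots,Z_N\in\fg$
\begin{equation}
  \label{e:localized}
\|D_{Z_1}\cdots D_{Z_N}F\|_{L^2}=\mathcal O(1).
\end{equation}
\end{lemm}
\begin{proof}
Let $E$ run over the basis vectors of the upper triangular root spaces
$\fg_\alpha$. Near $eM$ use the coordinates
$\zeta\mapsto\exp(\sum\zeta_E(E-E^*))M$. We identify functions with
half-densities, so that the $L^2$ norm is taken with respect to $d\zeta$.
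Fix a real $f\in C_0^\infty$ of norm one and put $f_s(\zeta)=s^{-\dim(K/M)/2}f(\zeta/s)$.
Define $F=\iota f_{\sqrt h}$. Since $\sigma_Z-\langle\tau,Z\rangle=\mathcal O(|\zeta|)$,
formula~\eqref{e:model} gives~\eqref{e:localized}.

We have $\sigma_E=-\alpha(\tau)\zeta_E+\mathcal O(|\zeta|^2)$. Therefore
$$
\begin{aligned}
\mathsf q_E&:=-{h\,d\pi_j(E)\over i\alpha(\tau)}
=\zeta_E+\mathcal O(|\zeta|^2)+h\big(\mathcal O(|\zeta|)\partial_\zeta+\mathcal O(1)\big),\\
\mathsf p_E&:=-d\pi_j(E-E^*)=\partial_{\zeta_E}+\mathcal O(|\zeta|)\partial_\zeta+\mathcal O(1).
\end{aligned}
$$
The operator $\mathcal G={1\over 2}\sum_E(\mathsf q_E\mathsf p_E+\mathsf p_E\mathsf q_E)$
is skew-symmetric. For small $s\geq\sqrt h$, we have in $L^2$
$$
s\partial_sf_s=-\mathcal Gf_s+\mathcal O(s),\qquad
\mathsf q_Ef_s=\mathcal O(s),\qquad
\mathsf p_Ef_s=\mathcal O(1/s).
$$
By~\eqref{e:toeplitz}, $[\mathsf q_E,\mathcal T_\varphi]=\mathcal O(h)$ and
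$[\mathsf p_E,\mathcal T_\varphi]=\mathcal O(1)$ in operator norm. Hence
$$
s\partial_s\langle\mathcal T_\varphi f_s,f_s\rangle
=\langle[\mathcal G,\mathcal T_\varphi]f_s,f_s\rangle+\mathcal O(s)
=\mathcal O(s+h/s)=\mathcal O(s).
$$
Integrating, we get
$\int\varphi\,d\mu_j=\langle\mathcal T_\varphi f_s,f_s\rangle+\mathcal O(s)$.
It remains to let $j\to\infty$ and then $s\to 0$.
\end{proof}

\subsection{The propagators}

Fix a basis $(Z_l)$ of $\fg$ made of the root vectors above and a basis of the
diagonal subalgebra. Use the coordinates $\langle\xi,Z_l\rangle$ on $\fg$, with
partial derivatives $\partial_l$. Let $\Op$ be the linear map from polynomials on
$\fg$ to differential operators on $X$ which sends $\langle\cdot,Z\rangle^N$ to
$({h\over i}Z)^N$. Checking on such powers, we obtain the Leibniz rule
\begin{equation}
  \label{e:leibniz}
\Op(p)(\psi f)=\sum_{N\geq 0}{(h/i)^N\over N!}\sum_{l_1,\dots,l_N}
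(Z_{l_1}\cdots Z_{l_N}\psi)\Op(\partial_{l_1}\cdots\partial_{l_N}p)f.
\end{equation}
In the same way, if $F'$ is $F$ or $D_ZF$, then~\eqref{e:localized} gives
\begin{equation}
  \label{e:taylor}
\Op(p)F'=p(\tau)F'+h^{1/2}\sum_l\partial_lp(\tau)D_{Z_l}F'+\mathcal O(h)_{L^2}.
\end{equation}

The gradients at $\tau$ of the invariant polynomials $\Re\tr\xi^N$,
$2\leq N\leq n$, form a basis of $\fa$ by the Vandermonde determinant.
So for $H\in\fa$ there is a unique linear combination $p_H$ of them with
$\nabla p_H(\tau)=H$. Its coefficients are linear in $H$ and bounded in $j$.
Differentiating the identity $\nabla p_H(g\xi g^{-1})=g\nabla p_H(\xi)g^{-1}$, we
see that the Hessian of $p_H$ at $\tau$ acts on $\fg_{\pm\alpha}$ as the scalar
$\alpha(H)/\alpha(\tau)$. Thus if $Z_l=E_k\in\fg_\alpha$, then
\begin{equation}
  \label{e:hessian}
\partial_lp_H(\tau+\xi)={\alpha(H)\over\alpha(\tau)}\langle\xi,E_k^*\rangle+\mathcal O(|\xi|^2).
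\end{equation}

The operator $\Op(p_H)$ is central and symmetric. It therefore acts by a real
scalar on each irreducible summand of $L^2(X)$. Let $\lambda(H)$ be that scalar
on the range of $\iota$, and put
$$
\Lambda(H)={\Op(p_H)-\lambda(H)\over h},\qquad
\mathcal U(t)=e^{-i\Lambda(t)},\quad t\in\fa.
$$
Then $\mathcal U$ is a unitary representation of $\fa$ on $L^2(X)$, and
$\mathcal U(t)F=F$.

\subsection{Propagation up to the Ehrenfest time}

Take $t\in\fa\setminus\{0\}$ and a root $\alpha$ with $\alpha(t)=\|t\|$. Put
\begin{equation}
  \label{e:delta-eta}
\delta=h^{1/2}e^{\alpha(t)},\qquad
\eta=h^{1/2}\max_{\beta\neq\alpha}e^{\beta(t)},
\end{equation}
so that $h^{1/2}\leq\eta\leq\delta$. Let $|y|_{\alpha,N}$ be the largest sup norm
of the derivatives of $y$ of order at most $N$ along $E_1,\dots,E_d$.
The next statement keeps track of these derivatives separately from the others.
\begin{prop}
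  \label{l:egorov}
Assume that $\delta\leq 1$. Then for all $y\in C^\infty(X)$ we have in $L^2(X)$
\begin{align}
  \label{e:egorov-1}
\mathcal U(t)(yF)&=y_tF+\mathcal O\big(\delta|y|_{\alpha,1}+\eta\|y\|_{C^n}\big),\\
  \label{e:egorov-2}
\mathcal U(t)(yF)&=y_tF-{\delta\over\alpha(\tau)}\sum_{k=1}^d(E_ky)_tD_{E_k^*}F
+\mathcal O\big(\delta^2|y|_{\alpha,2}+\eta\|y\|_{C^{n+1}}\big).
\end{align}
\end{prop}
\begin{proof}
Put $H=t/\|t\|$, so that $\alpha(H)=1$. We first show that for $F'=F$ or $D_ZF$,
\begin{equation}
  \label{e:generator}
i\Lambda(H)(\psi_tF')=(H\psi_t)F'
+{\delta\over\alpha(\tau)}\sum_k(E_k\psi)_tD_{E_k^*}F'+\mathcal O(\eta\|\psi\|_{C^n}).
\end{equation}
Use~\eqref{e:leibniz}. The term $N=0$ is cancelled by $\lambda(H)$.
By~\eqref{e:expansion}, each $E_k$ falling on $\psi_t$ costs a factor
$h^{-1/2}\delta$, and every other $Z_l$ costs at most $h^{-1/2}\eta$.
By~\eqref{e:taylor} and~\eqref{e:hessian}, the terms with $N=1$ give the two
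main terms of~\eqref{e:generator} up to the stated error.
A term with $N=2$ is $\mathcal O(\eta\|\psi\|_{C^2})$ unless both derivatives are
along $\fg_\alpha$. In that case the corresponding second derivative of $p_H$
vanishes at $\tau$ by~\eqref{e:hessian}, and the term is
$\mathcal O(h^{1/2}\|\psi\|_{C^2})$. The terms with $3\leq N\leq n$ are
$\mathcal O(h^{N/2-1}\|\psi\|_{C^n})$. This proves~\eqref{e:generator}.

Now replace $t$ by $sH$, $0\leq s\leq\|t\|$, with corresponding parameters
$\delta(s),\eta(s)$. Let $\mathcal A(s)$ be the sum of the two main terms
in~\eqref{e:egorov-2}. Note that $\partial_s\psi_{sH}=-H\psi_{sH}$ and
$\partial_s\delta(s)=\delta(s)$. Applying~\eqref{e:generator} to each term, we get
$$
\begin{aligned}
(\partial_s+i\Lambda(H))(y_{sH}F)&=\mathcal O\big(\delta(s)|y|_{\alpha,1}+\eta(s)\|y\|_{C^n}\big),\\
(\partial_s+i\Lambda(H))\mathcal A(s)&=\mathcal O\big(\delta(s)^2|y|_{\alpha,2}+\eta(s)\|y\|_{C^{n+1}}\big).
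\end{aligned}
$$
Also $\mathcal A(0)=yF+\mathcal O(h^{1/2}\|y\|_{C^1})$. Since $n\geq 3$, the root
$\alpha$ is a sum of two roots, so $\eta(s)=h^{1/2}e^{\gamma s}$ with
$\gamma\geq 1/2$. Duhamel's formula now gives both estimates.
\end{proof}
Pairing~\eqref{e:egorov-1} with $F=\mathcal U(t)F$, we obtain
\begin{equation}
  \label{e:invariance}
\int y_t\,d\mu_j=\int y\,d\mu_j+\mathcal O\big(h^{1/2}e^{\|t\|}\|y\|_{C^n}\big)
\quad\text{for }\|t\|\leq T/2.
\end{equation}
In particular $\mu$ is $A$-invariant. Note that $y$ may depend on $j$ in all of
these estimates.

It is convenient to pass to the limit in a Hilbert space. Fix a nonprincipal
ultrafilter on the indices $j$. Let $\mathcal H$ be the Hilbert space obtained
from bounded sequences in $L^2(X)$ by taking the limit of inner products along
the ultrafilter. By Lemma~\ref{l:packets}, the map $\varphi\mapsto(\varphi F_j)_j$
extends to an isometry
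$$
J:L^2(X,\mu)\to\mathcal H.
$$
We apply $J$ to matrix valued functions entry by entry, and use the
Hilbert--Schmidt inner product on matrices. Define a unitary representation of
$\fa$ on $\mathcal H$ by
$$
U(v)=\big(\mathcal U(Tv)\big)_j,\quad v\in\fa.
$$
It fixes $J1$. For fixed $s\in\fa$, estimate~\eqref{e:egorov-1} and density give
\begin{equation}
  \label{e:bounded-shift}
\big(\mathcal U(s)\big)_j\,J\varphi=J\varphi_s,\quad\varphi\in L^2(X,\mu).
\end{equation}
So bounded shifts of time do not affect $J\varphi$ when $\varphi$ is $A$-invariant.

\section{Uncertainty principle}
  \label{s:uncertainty}

We first prove an estimate for test functions which may depend on $j$.
We then apply it to test functions built from the leafwise measures of $\mu$.

\subsection{A commutator estimate}

Think of $y$ and $y'$ below as local coordinates along $\fg_\alpha$ and
$\fg_{-\alpha}$. If both nearly vanish where $F$ lives, then their gradients must
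be nearly orthogonal after propagation.
\begin{prop}
  \label{l:commutator}
Let $t,\alpha,\delta,\eta$ be as in~\eqref{e:delta-eta}, with $\delta\leq 1$.
Assume that $y,y'\in C^\infty(X)$ are real valued and
$$
|y|_{\alpha,2},\ |y'|_{-\alpha,2}\leq C_0,\qquad
\|y\|_{C^{n+1}},\ \|y'\|_{C^{n+1}}\leq R.
$$
Then, with $C$ depending on $C_0$ but not on $R$ or $t$,
\begin{equation}
  \label{e:commutator}
\Big|\sum_k\big\langle\mathcal U(2t)\big((E_ky)F\big),(E_k^*y')F\big\rangle\Big|
\leq C\Big(\delta+{\|yF\|+\|y'F\|+\eta R\over\delta^2}\Big).
\end{equation}
\end{prop}
\begin{proof}
The pair $(-t,-\alpha)$ has the same parameters $\delta,\eta$. Put
$q_k=(E_ky)_t$, $q'_k=(E_k^*y')_{-t}$, $\lambda=\delta/\alpha(\tau)$, and
$$
f=y_tF-\lambda\sum_kq_kD_{E_k^*}F,\qquad
f'=y'_{-t}F+\lambda\sum_kq'_kD_{E_k}F.
$$
These vectors have bounded norms. By~\eqref{e:egorov-2} and unitarity,
$\|f\|\leq\|yF\|+C(\delta^2+\eta R)$, and similarly for $f'$. Therefore
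\begin{equation}
  \label{e:upper}
|\langle f,f'\rangle|\leq C\big(\delta^4+\|yF\|+\|y'F\|+\eta R\big).
\end{equation}

We next compute $\Im\langle f,f'\rangle$ in terms of
$\mathcal I=\sum_k\int q_kq'_k\,d\mu_j$. The inner product
$\langle y_tF,y'_{-t}F\rangle$ is real. For real $\psi$, integration by parts gives
$$
\Im\langle\psi F,D_ZF\rangle=-{h^{1/2}\over 2}\int Z\psi\,d\mu_j.
$$
By~\eqref{e:expansion}, we have $h^{1/2}E_k(y_tq'_k)=\delta q_kq'_k+\mathcal O(\eta R)$,
and the same formula holds for $h^{1/2}E_k^*(q_ky'_{-t})$. So each of the two
cross terms in $\langle f,f'\rangle$ has imaginary part
$-\lambda\delta\mathcal I/2+\mathcal O(\eta R)$.

For the last term, \eqref{e:pairing} and~\eqref{e:localized} give
$$
[D_{E_{k'}},D_{E_k^*}]F=-i\alpha(\tau)\one_{k=k'}F+\mathcal O(h^{1/2}).
$$
The commutators of $q_kq'_{k'}$ with $D_{E_{k'}}$ and $D_{E_k^*}$ are
$\mathcal O(\delta+\eta R)$. Hence
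$$
\Im\langle q_kq'_{k'}D_{E_k^*}F,D_{E_{k'}}F\rangle
=-{\alpha(\tau)\over 2}\one_{k=k'}\int q_kq'_k\,d\mu_j+\mathcal O(\delta+\eta R).
$$
Multiplying by $-\lambda^2$ and summing, we get the contribution
$\lambda\delta\mathcal I/2+\mathcal O(\delta^3+\eta R)$. Altogether,
$$
\Im\langle f,f'\rangle=-{\delta^2\over 2\alpha(\tau)}\mathcal I+\mathcal O(\delta^3+\eta R).
$$
By~\eqref{e:upper}, $|\mathcal I|$ is bounded by the right-hand side
of~\eqref{e:commutator}. Finally, \eqref{e:egorov-1} applied to $E_ky$ and
$E_k^*y'$ shows that the sum in~\eqref{e:commutator} equals
$\mathcal I+\mathcal O(\delta+\eta R)$.
\end{proof}

\subsection{Leafwise measures}

Let $\mu_x^\alpha$ be the leafwise measures of $\mu$ along the orbits of
$\exp\fg_\alpha$, viewed as measures on $\fg_\alpha$. We use the following
standard facts, for which see~\cite[\S\S6--7]{EL10}.
\begin{itemize}
\item In a flow box, the conditional measure of $\mu$ on the plaque through
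a typical point $x$ is proportional to the restriction of $\mu_x^\alpha$.
\item The leafwise measures of $\mu$ agree almost everywhere with those of its
$A$-ergodic components.
\item An $A$-invariant Borel function is constant along the orbits of
$\exp\fg_\alpha$ on a set of full measure. This is Hopf's argument.
\end{itemize}
Define
$$
P_\alpha(x)\subset\fg_\alpha
$$
to be the real linear span of the support of $\mu_x^\alpha$. Since $A$ acts on
$\fg_\alpha$ by scalars, $P_\alpha$ is $A$-invariant. We identify
$\fg_{\pm\alpha}$ with $\mathbb R^d$ by the bases $E_k$, $E_k^*$. Let
$\Pi_{\pm\alpha}(x)$ be the matrix of the orthogonal projection onto
$P_{\pm\alpha}(x)^\perp$.

Directions orthogonal to $P_\alpha$ produce test functions for
Proposition~\ref{l:commutator}:
\begin{lemm}
  \label{l:coordinate}
Let $\omega:X\to\mathbb R^d$ be a bounded $A$-invariant Borel function with
$\omega\perp P_\alpha$ almost everywhere. Then there is $C_0$ such that for each
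$\varepsilon>0$ there exists a real $y\in C^\infty(X)$ with
$$
|y|_{\alpha,2}\leq C_0,\qquad
\|y\|_{L^2(\mu)}+\sum_k\|E_ky-\omega_k\|_{L^2(\mu)}\leq\varepsilon.
$$
\end{lemm}
\begin{proof}
Cover $X$ by finitely many flow boxes, and take a subordinate smooth partition of
unity $\rho_l$. Each box has coordinates $(\vartheta,q)$, where $\vartheta$
labels the plaques, $q$ lies in a ball in $\mathbb R^d$, and $E_k=\partial_{q_k}$.

On almost every plaque, $\omega$ is constant almost everywhere, and the
conditional measure is carried by a translate of $P_\alpha$. So there are bounded
Borel functions $\mathsf a_l(\vartheta),\mathsf b_l(\vartheta)$ such that
$$
\omega=\mathsf a_l(\vartheta),\qquad
\mathsf a_l(\vartheta)\cdot q=\mathsf b_l(\vartheta)
\qquad\text{$\mu$-almost everywhere in the $l$-th box}.
$$
The function $\sum_l\rho_l(\mathsf a_l\cdot q-\mathsf b_l)$ vanishes almost
everywhere, and its gradient along the plaques equals $\omega$ almost everywhere.
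To obtain $y$, approximate $\mathsf a_l,\mathsf b_l$ in $L^2(\mu)$ by smooth
functions of $\vartheta$ which are uniformly bounded. Derivatives along the
plaques do not fall on these functions, so $C_0$ does not depend on $\varepsilon$.
\end{proof}

\subsection{Orthogonality at the Ehrenfest time}

\begin{prop}
  \label{l:orthogonality}
Assume that $v\in\fa$ and $\|v\|=\alpha(v)=1$. Let $\Omega,\Omega'$ be bounded
$A$-invariant Borel functions with values in real $d\times d$ matrices. Assume
that the columns of $\Omega$ are orthogonal to $P_\alpha$, and those of $\Omega'$
are orthogonal to $P_{-\alpha}$. Then
$$
\langle U(v)J\Omega,J\Omega'\rangle=0.
$$
\end{prop}
\begin{proof}
It is enough to treat one column $\omega$ of $\Omega$ and the corresponding
column $\omega'$ of $\Omega'$. Choose $y,y'$ for them by
Lemma~\ref{l:coordinate}, and let $R_\varepsilon$ bound their $C^{n+1}$ norms.
For $\ell,\ell'>0$ and large $j$, put
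$$
t=(T/2-\ell-\ell')v+\ell'v_\alpha.
$$
Then $\alpha(t)=T/2-\ell$, and $\beta(t)\leq T/2-\ell-\ell'/2$ for
$\beta\neq\alpha$. Thus $\delta=e^{-\ell}$ and $\eta\leq e^{-\ell'/2}$.
The difference $2t-Tv$ does not depend on $j$. By~\eqref{e:bounded-shift} and
Proposition~\ref{l:commutator},
$$
|\langle U(v)J\omega,J\omega'\rangle|
\leq C\big(e^{-\ell}+e^{2\ell}(\varepsilon+e^{-\ell'/2}R_\varepsilon)\big).
$$
Let $\ell'\to\infty$, then $\varepsilon\to 0$, then $\ell\to\infty$.
\end{proof}
\Remark Suppose that $P_\alpha=0$ on an invariant set $B$ and
$P_{-\alpha}\neq\fg_{-\alpha}$ on an invariant set $B'$. Take $\Omega$ to be
$\one_B$ times the identity, and
$\Omega'=\one_{B'}\Pi_{-\alpha}/\rank\Pi_{-\alpha}$. Since $\tr\Omega'=\one_{B'}$,
we get
\begin{equation}
  \label{e:orth-sets}
\langle U(v)J\one_B,J\one_{B'}\rangle=0.
\end{equation}

\section{Reduction to real forms}
  \label{s:reduction}

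Here we sort the ergodic components of $\mu$ into four classes, and bound the
mass of two of them by the weight of Haar measure.

\subsection{Ergodic components}

For $\alpha=(a,b)$, write $P_{ab}\subset\DD$ for the set of entries of the
matrices in $P_\alpha$. We use three published results. Let $\mu'$ be an
$A$-invariant and ergodic probability measure on $X$.
\begin{enumerate}
\item \emph{Entropy formula} (\cite{EK05}; see also~\cite[\S\S7, 9]{EL10}).
The entropy of $e^t$ is $\sum_\alpha s_\alpha\max(\alpha(t),0)$, with a suitable
sign convention for $t$. Here $s_\alpha\geq 0$, and $s_\alpha=0$ exactly when the
leafwise measures along $\fg_\alpha$ are trivial.
\item \emph{High entropy theorem} (Einsiedler--Katok~\cite{EK05}; see
also~\cite[\S9]{EL10}). If the roots $\alpha,\beta$ are not proportional, then for
almost every $x$ the measure $\mu'$ is invariant under the group commutators of
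elements in the supports of its leafwise measures at $x$ along $\exp\fg_\alpha$
and $\exp\fg_\beta$.
\item \emph{Ratner's theorem}~\cite{Ra91}. If $\mu'$ is invariant and ergodic
under a connected subgroup $L$ generated by unipotents, then it is the Haar
measure on a closed orbit of a closed connected subgroup $L'\supset L$.
\end{enumerate}

To describe real forms, view $\mathbb C$ as a subfield of
$\mathbb H=\mathbb C\oplus\mathbb C\mathbf j$. Let $\mathcal V$ be the
$G$-conjugacy class of the scalar matrix $\mathbf j$ in $M_n(\mathbb H)$.
It is closed, since
$$
\mathcal V=\begin{cases}
\{S\mid S^2=-1\},&\DD=\mathbb H,\\
\{B\mathbf j\mid B\in\SL_n(\mathbb C),\ B\overline B=1\},&\DD=\mathbb C.
\end{cases}
$$
The stabilizer $Z(S)\subset G$ of $S\in\mathcal V$ is conjugate to
$\SL_n(\mathbb R)$ if $\DD=\mathbb C$, and to $\SL_n(\mathbb C)\cdot U(1)$ if
$\DD=\mathbb H$. If $S$ is diagonal, its entries are unit imaginary quaternions,
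$A\subset Z(S)$, and $\operatorname{Lie}Z(S)$ meets $\fg_{(a,b)}$ in the subspace
\begin{equation}
  \label{e:kernel}
\{q\in\DD\mid S_{aa}q=qS_{bb}\},
\end{equation}
which has dimension $d/2$.

\begin{lemm}
  \label{l:classes}
Up to a null set, $X$ is the disjoint union of the following $A$-invariant sets.
\begin{itemize}
\item $X_{\mathrm{Haar}}$: all $P_{ab}$ equal $\DD$, and the ergodic component is $\vol$.
\item $X_{\mathrm{red}}$: there is a proper nonempty $I\subset\{1,\dots,n\}$ with
$P_{ab}=P_{ba}=0$ for all $a\in I$, $b\notin I$.
\item $X_1$: we have $\DD=\mathbb H$, and all $P_{ab}$ have dimension $1$.
\item $X_*$: there is a diagonal $S\in\mathcal V$ such that every $P_{ab}$ is given
by~\eqref{e:kernel}. The component is the Haar measure on a closed orbit $xL'$,
where $L'\subset Z(S)$ and $Z(S)/L'$ is compact.
\end{itemize}
On $X_*$ we have $\Pi_\alpha=\Pi_{-\alpha}$ for all $\alpha$.
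\end{lemm}
\begin{proof}
Fix an ergodic component. Let $Q_{ab}\subset\DD$ correspond to the elements of
$\exp\fg_{(a,b)}$ which preserve it. This is a closed subgroup invariant under
dilations, hence a real subspace, and $Q_{ab}\subset P_{ab}$.
By the high entropy theorem,
\begin{equation}
  \label{e:products}
P_{ab}P_{bc}\subset Q_{ac}\subset P_{ac}\quad\text{for distinct }a,b,c.
\end{equation}

Suppose that some $P_{ca}$ is zero. Let $I$ consist of $c$ and all $b$ with
$P_{cb}\neq 0$. Then $a\notin I$, and by~\eqref{e:products} we have $P_{a'b'}=0$
whenever $a'\in I$, $b'\notin I$. The elements $\exp(\pm e_I)$ have the same
entropy, so the entropy formula gives $P_{b'a'}=0$ as well.
This is the case $X_{\mathrm{red}}$.

Suppose now that all $P_{ab}$ are nonzero. By~\eqref{e:products} they all have the
same dimension, and $P_{ab}=Q_{ab}$. Conjugating by an element of $M$, we may
assume that $1\in P_{1b}$ for all $b$. For distinct $a,b\geq 2$,
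\eqref{e:products} then gives $P_{a1}=P_{ab}=P_{1b}$. So every $P_{ab}$
contains $1$. Using~\eqref{e:products} again, all $P_{ab}$ are equal to one real
subalgebra $\mathbb F\subset\DD$. If $\mathbb F=\DD$, the component is
$G$-invariant. If $\dim\mathbb F=1$ and $d=4$, we are in the case $X_1$.

Otherwise $\dim\mathbb F=d/2$. After a further conjugation by $M$, $\mathbb F$ is
the centralizer of $\mathbf j$ in $\DD$. The component is invariant under
$L=\SL_n(\mathbb F)$, and it is $L$-ergodic because $A\subset L$.
Let $L'$ be given by Ratner's theorem. Its Lie algebra is normalized by $A$ and
meets each root space in $\mathbb F$. A diagonal element $z$ of it satisfies
$z_a\mathbb F-\mathbb Fz_b\subset\mathbb F$ in the sense that
$z_aq-qz_b\in\mathbb F$ for all $q\in\mathbb F$ and $a\neq b$. This forces all
$z_a\in\mathbb F$; when $\DD=\mathbb C$ we also use $\tr z=0$. Thus
$L\subset L'\subset Z(\mathbf j)$, and $Z(\mathbf j)/L$ is compact.

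The last statement holds because conjugating the equation in~\eqref{e:kernel}
gives $P_{ba}=\overline{P_{ab}}$.
\end{proof}

\subsection{The mass outside of real forms}

Put
$$
w=\mu(X_{\mathrm{Haar}}),\qquad w'=2^{n-1}w.
$$
Then $\mu\geq w\vol$, and our task is to bound $w'$ from below.
\begin{prop}
  \label{l:reduction}
We have $\mu(X_{\mathrm{Haar}}\cup X_{\mathrm{red}})\leq w'$ and
$\mu(X\setminus X_*)\leq 3w'$.
\end{prop}
\begin{proof}
Fix a proper nonempty set $I$ of indices. Let $B_I$ be the set where
$P_{ab}=P_{ba}=0$ for all $a\in I$, $b\notin I$. Every such root $\alpha=(a,b)$
satisfies $\alpha(e_I)=\|e_I\|=1$.

By Lemma~\ref{l:classes}, outside of $X_{\mathrm{Haar}}$ we have $P_{ba}\neq\DD$
for at least one of these pairs. Indeed, on $X_{\mathrm{red}}$ some such pair is
separated by the set of indices which defines the reducibility.
Partition $X\setminus X_{\mathrm{Haar}}$ according to the first such pair, and
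apply~\eqref{e:orth-sets} with $v=e_I$ to each piece. Since $U(e_I)$ fixes $J1$,
we obtain
$$
\mu(B_I)=\langle U(e_I)J\one_{B_I},J1\rangle
=\langle U(e_I)J\one_{B_I},J\one_{X_{\mathrm{Haar}}}\rangle
\leq\sqrt{\mu(B_I)\,w}.
$$
So $\mu(B_I)\leq w$. The set $X_{\mathrm{red}}$ is covered by $2^{n-1}-1$ of the
sets $B_I$, which proves the first bound.

Next, fix $\alpha$ and write $2\Pi_{\pm\alpha}=1+\Sigma_\pm$. The matrices
$\Sigma_\pm$ have Hilbert--Schmidt norm $\sqrt d$ and trace
$d-2\dim P_{\pm\alpha}$. Proposition~\ref{l:orthogonality} gives
$$
0=d+\int(\tr\Sigma_++\tr\Sigma_-)\,d\mu+\langle U(v_\alpha)J\Sigma_+,J\Sigma_-\rangle.
$$
The last term has absolute value at most $d$. Therefore
$$
\int(\dim P_\alpha+\dim P_{-\alpha}-d)\,d\mu\geq 0.
$$
For $d=4$ the integrand equals $-2$ on $X_1$, vanishes on $X_*$, and is at most
$4$ elsewhere. Hence $\mu(X_1)\leq 2w'$, which proves the second bound.
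\end{proof}

\section{Concentration near real forms}
  \label{s:real-forms}

It remains to show that $X_*$ cannot carry almost all of the mass. This requires
information about $\mu_j$ which is lost in the limit $\mu$.

\subsection{Sheets}
  \label{s:sheets}

Let $\mathcal V_\Gamma$ be the set of $S\in\mathcal V$ such that
$\Gamma\cap Z(S)$ is cocompact in $Z(S)$. This set is countable. Indeed,
$\Gamma\cap Z(S)$ is finitely generated. By the Borel density theorem its Zariski
closure contains the noncompact simple factor of $Z(S)$, and only finitely many
elements of $\mathcal V$ commute with that factor.
Each $\Gamma$-orbit in $\mathcal V_\Gamma$ is closed, because $\Gamma Z(S)$ is
closed in $G$. Being also countable and homogeneous, it is discrete.

Fix a finite union $\mathcal S$ of $\Gamma$-orbits in $\mathcal V_\Gamma$.
For $x=\Gamma g$, we call the elements of
$$
\mathcal S(x)=\{g^{-1}Sg\mid S\in\mathcal S\}
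$$
the \emph{sheets} at $x$. They satisfy $\mathcal S(xg')=g'^{-1}\mathcal S(x)g'$.
Let $|S|_\off$ be the largest absolute value of an off-diagonal entry of $S$.
Since $S^2=-1$, the set $\{S\in\mathcal V\mid|S|_\off\leq 2\}$ is compact.
As $X$ is compact, there is $N_0=N_0(\mathcal S)$ such that every point has at
most $N_0$ sheets in this set.

We record two consequences of Lemma~\ref{l:classes}.
\begin{enumerate}
\item[(S1)] For each $\varepsilon>0$, we can choose $\mathcal S$ so that every
point of $X_*$ outside a set of measure $\varepsilon$ has a diagonal sheet.
\item[(S2)] For almost every $x\in X_*$ and \emph{every} diagonal sheet $S$ at
$x$, the spaces $P_{ab}(x)$ are given by~\eqref{e:kernel}.
\end{enumerate}
The first follows from countability of $\mathcal V_\Gamma$. For the second, the
orbit $xZ(S)$ is compact and $A$-invariant. So it contains the closure of $xA$,
which is $xL'$ for almost every $x$. Hence $P_{ab}(x)$ is contained
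in~\eqref{e:kernel}, and the dimensions agree.

\subsection{Mass at intermediate distances}

Put $\kappa=1/(8n)$. For $0<r<1$, define
$$
W_j(r)=\{x\in X\mid h^\kappa\leq|S|_\off\leq r\text{ for some }S\in\mathcal S(x)\}.
$$
The following estimate is the main step of the proof. Its right-hand side does
not depend on $\mathcal S$.
\begin{prop}
  \label{l:gap}
We have
$$
\lim_{r\to 0}\,\limsup_{j\to\infty}\mu_j\big(W_j(r)\big)\leq 2n^2w'.
$$
\end{prop}
\begin{proof}
Fix distinct indices $a,b,c$ and put $\alpha=(a,b)$. In this proof constants may
depend on $\mathcal S$, but not on $r$ unless indicated.

\smallskip\noindent
\emph{Step 1: a linear coordinate.}
Move $x$ by the element of $\exp\fg_\alpha$ with entry $q\in\DD$. The
off-diagonal entries of a sheet $S$ change as follows, for $l\neq a,b$:
\begin{equation}
  \label{e:shear}
\begin{gathered}
S_{lb}\mapsto S_{lb}+S_{la}q,\qquad S_{al}\mapsto S_{al}-qS_{bl},\\
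S_{ab}\mapsto S_{ab}+S_{aa}q-qS_{bb}-qS_{ba}q.
\end{gathered}
\end{equation}
The other off-diagonal entries do not change. In particular, where
$S_{ca}\neq 0$ the function
$$
z(S)=S_{ca}^{-1}S_{cb}\in\DD
$$
transforms by $z\mapsto z+q$. So its components in the basis $E_1,\dots,E_d$
satisfy $E_{k'}z_k=\one_{k=k'}$.

Fix a smooth $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Define
$$
\chi(S)=\psi(|z|)\,\psi(|S_{ab}|)\,\big(1-\psi(2h^{-\kappa}|S_{ca}|)\big)
\prod_{a'\neq b',\ (a',b')\neq(a,b)}\psi\big(|S_{a'b'}|/r\big).
$$
By~\eqref{e:shear}, the derivatives of $\chi$ along $\fg_\alpha$ up to order $2$
are bounded uniformly in $r$ and $h$. Indeed, $S_{ca}$ does not change, and the
entries in the last product change at rate $\mathcal O(r)$ on the support of
$\chi$. Since $\chi\geq 0$, it also follows that $|E_k\chi|^2\leq C\chi$.

With all sums taken over $S\in\mathcal S(x)$, put
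$$
\phi=\sum\chi,\qquad
\varphi={2\phi\over 1+\phi},\qquad
y_k={2\over 1+\phi}\sum\chi z_k,\qquad
g=\sum\chi|z|^2.
$$
Each sum has at most $N_0$ nonzero terms. These functions are smooth, and their
$C^{n+1}$ norms are at most
\begin{equation}
  \label{e:rough}
C_rh^{-\kappa(n+1)}\leq C_rh^{-1/6}.
\end{equation}
Moreover $0\leq\varphi\leq 2$, and
\begin{equation}
  \label{e:hidden}
|y_k|_{\alpha,2}\leq C,\qquad
|y_k|+|E_{k'}y_k-\one_{k=k'}\varphi|\leq C\sqrt g.
\end{equation}

\smallskip\noindent
\emph{Step 2: the coordinate is small on the eigenfunction.}
Let $m\geq 0$ be an integer. Passing from $x$ to $xe^{-mv_\alpha}$ multiplies
$S_{ab}$ and $z$ by $e^m$. It multiplies every other entry by a factor at least
$e^{-m}$. Hence a sheet $S$ at $x$ contributes to $g_{mv_\alpha}(x)$ only if
$$
e^m|z|\leq 2,\qquad |S|_\off\leq\max(2,2re^m),
$$
and its contribution is at most $e^{2m}|z|^2$. Summing a geometric series, we get
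$$
\sum_{0\leq m\leq\log(1/r)}g_{mv_\alpha}\leq 5N_0.
$$
By~\eqref{e:invariance} and~\eqref{e:rough}, all terms of this sum have the same
integral against $\mu_j$ up to $o(1)$. Therefore
\begin{equation}
  \label{e:g-small}
\limsup_{j\to\infty}\int g\,d\mu_j\leq{5N_0\over\log(1/r)}.
\end{equation}

\smallskip\noindent
\emph{Step 3: the uncertainty principle.}
Let $B'$ be the set where $P_{-\alpha}\neq\fg_{-\alpha}$. Its complement lies in
$X_{\mathrm{Haar}}\cup X_{\mathrm{red}}$, so it has measure at most $w'$.
Apply Lemma~\ref{l:coordinate} with the root $-\alpha$ to the columns of
$\one_{B'}\Pi_{-\alpha}/\rank\Pi_{-\alpha}$. We obtain functions
$y'_1,\dots,y'_d$, independent of $j$, such that $\varphi'=\sum_kE_k^*y'_k$
satisfies
$$
\|1-\varphi'\|_{L^2(\mu)}\leq\sqrt{w'}+d\varepsilon.
$$

Take $t=(T/2-\ell)v_\alpha$. Then $\delta=e^{-\ell}$ and $\eta\leq h^{1/4}$.
By~\eqref{e:rough}, the term $\eta R$ in Proposition~\ref{l:commutator} tends to
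zero. Apply that proposition to the pairs $(y_k,y'_k)$ and sum over $k$.
Using~\eqref{e:hidden} and~\eqref{e:g-small}, we get
$$
\limsup_{j\to\infty}|\langle\mathcal U(2t)(\varphi F),\varphi'F\rangle|
\leq\mathcal E:=C\Big(e^{-\ell}+e^{2\ell}\big(\varepsilon+(\log(1/r))^{-1/2}\big)\Big).
$$
On the other hand,
$\langle\mathcal U(2t)(\varphi F),F\rangle=\int\varphi\,d\mu_j$ and
$\|\varphi F\|^2\leq 2\int\varphi\,d\mu_j$. So the number
$I(r)=\limsup_j\int\varphi\,d\mu_j$ satisfies
$$
I(r)\leq\sqrt{2I(r)}\,\big(\sqrt{w'}+d\varepsilon\big)+\mathcal E.
$$
Letting $r\to 0$, then $\varepsilon\to 0$, then $\ell\to\infty$, we obtain
\begin{equation}
  \label{e:one-triple}
\limsup_{r\to 0}I(r)\leq 2w'.
\end{equation}

\smallskip\noindent
\emph{Step 4: covering $W_j(r)$.}
For each pair $c\neq a$, fix a third index $b$. This is possible since $n\geq 3$.
Let $x\in W_j(r)$, with corresponding sheet $S$, and choose $(c,a)$ such that
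$|S_{ca}|=|S|_\off$. For this triple $|z(S)|\leq 1$ and $\chi(S)=1$, so
$\varphi(x)\geq 1$. It remains to sum~\eqref{e:one-triple} over the $n(n-1)$ triples.
\end{proof}

\subsection{End of the proof}

From now on $C$ denotes absolute constants. Fix a root $\alpha=(a,b)$ and put
$$
\Pi=\one_{X_*}\Pi_\alpha=\one_{X_*}\Pi_{-\alpha}.
$$
We show that $\Pi$ changes little in a fixed fraction of the Ehrenfest time.
\begin{lemm}
  \label{l:no-turning}
We have
$$
\Big\|U\Big({v_\alpha\over 16n}\Big)J\Pi-J\Pi\Big\|^2\leq Cn^2w'.
$$
\end{lemm}
\begin{proof}
For $S\in\mathcal V$, let $\mathsf c_S:\DD\to\mathbb H$ be the map
$q\mapsto S_{aa}q-qS_{bb}$, and put $\Pi(S)={1\over 4}\mathsf c_S^*\mathsf c_S$.
This is a continuous function of the diagonal entries of $S$. If $S$ is diagonal,
the singular values of $\mathsf c_S$ are $0$ and $2$. So in that case $\Pi(S)$ is
the projection onto the orthogonal complement of~\eqref{e:kernel}.

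Fix $\varepsilon\in(0,1)$. By (S1), (S2), and Lusin's theorem, we can choose
$\mathcal S$ and a compact set $\mathcal C\subset X_*$ with the following
properties.
\begin{itemize}
\item $\mu(X\setminus\mathcal C)\leq 3w'+\varepsilon$, and $\Pi$ is continuous
on $\mathcal C$.
\item Each $x\in\mathcal C$ has a diagonal sheet, and $\Pi(S)=\Pi(x)$ for all
diagonal sheets $S$ at $x$.
\end{itemize}
Choose a smooth matrix valued function $\widetilde\Pi$ on $X$ with
$|\widetilde\Pi|\leq 2$ everywhere and $|\widetilde\Pi-\Pi|<\varepsilon$ on
$\mathcal C$. Then
\begin{equation}
  \label{e:pi-approx}
\|\widetilde\Pi-\Pi\|_{L^2(\mu)}^2\leq C(w'+\varepsilon).
\end{equation}

By compactness and Proposition~\ref{l:gap}, there are $r>0$ and an open set
$O\supset\mathcal C$ such that the following hold.
\begin{itemize}
\item Each $x\in O$ has a sheet with $|S|_\off<r$.
\item For $x\in O$, all sheets with $|S|_\off\leq r$ satisfy
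$|\Pi(S)-\widetilde\Pi(x)|\leq 2\varepsilon$.
\item $\limsup_j\mu_j(W_j(r))\leq 2n^2w'+\varepsilon$.
\end{itemize}

Put $s=Tv_\alpha/(16n)$, so that $e^{\|s\|}=h^{-\kappa/2}$. Assume that
$$
x\in O\setminus W_j(r),\qquad xe^{-s}\in O.
$$
Then $x$ has a sheet $S$ with $|S|_\off<h^\kappa$. The sheet $e^sSe^{-s}$ at
$xe^{-s}$ has the same diagonal entries. Its off-diagonal entries are at most
$h^{\kappa/2}$, which is less than $r$ for large $j$. Hence
$$
|\widetilde\Pi_s(x)-\widetilde\Pi(x)|\leq 4\varepsilon.
$$

The remaining points $x$ have $\mu_j$-measure at most
$C(n^2w'+\varepsilon)+o(1)$. To see this for the condition $xe^{-s}\notin O$,
apply~\eqref{e:invariance} to a smooth cutoff supported in $O$ and equal to $1$
on $\mathcal C$. We conclude that
$$
\limsup_{j\to\infty}\|(\widetilde\Pi_s-\widetilde\Pi)F\|^2\leq C(n^2w'+\varepsilon).
$$
By~\eqref{e:egorov-1}, $\mathcal U(s)(\widetilde\Pi F)=\widetilde\Pi_sF+o(1)$.
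Now use~\eqref{e:pi-approx} and let $\varepsilon\to 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $U$ is a unitary representation, we can apply Lemma~\ref{l:no-turning}
$16n$ times and use the triangle inequality. This gives
$$
\|U(v_\alpha)J\Pi-J\Pi\|^2\leq Cn^4w'.
$$
The columns of $\Pi$ are orthogonal to both $P_\alpha$ and $P_{-\alpha}$.
By Proposition~\ref{l:orthogonality}, the vectors $U(v_\alpha)J\Pi$ and $J\Pi$
are orthogonal. Since $\Pi$ has rank $d/2$ on $X_*$,
Proposition~\ref{l:reduction} gives
$$
\|U(v_\alpha)J\Pi-J\Pi\|^2=2\|J\Pi\|^2=d\,\mu(X_*)\geq 2(1-3w').
$$
Comparing the two bounds, we get $w'\geq 1/(Cn^4)$. Since $w'=2^{n-1}w$ and
$\mu\geq w\vol$, this proves~\eqref{e:main}.
\end{proof}

\end{document}
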